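\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\oP}{\overline{\mathbf P}}
\newcommand{\oE}{\overline{\mathbf E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf The Quartic Law for Soft Modes of Elastic Media in a Random Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
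\maketitle

\begin{abstract}
We study small oscillations of an elastic lattice around its ground state, in a smooth Gaussian pinning potential. We first derive a third order necessary condition for minimality, together with transversality estimates that are uniform in the volume. These are then used to prove that the density of frequencies of the infinite lattice satisfies $g(\omega)\sim g_0\,\omega^4$ as $\omega\to0$, with $0<g_0<\infty$. The result holds in every dimension, for every strength of the disorder, with or without a confining mass. It confirms, for this model, the law predicted by Aleiner and Ruzin and by Gurarie and Chalker.

\medskip
\noindent{\footnotesize{\bf AMS Mathematics Subject Classification.} 82B44, 60K35, 49K45.}
\end{abstract}

\section{Introduction}

Soft modes, that is, nearly degenerate directions of the Hessian at an energy minimum, govern the low frequency response of glasses and of pinned elastic media \cite{AR,Fo,GC,LB}. Their density is expected to vanish like the fourth power of the frequency. In this paper we prove this law for the ground state of an elastic lattice in a random potential.

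Fix a dimension $d\ge1$ and a mass $m\ge0$. For a finite set $\Lambda\subset\Z^d$, consider the problem
\begin{equation}\label{en}
\hbox{minimize:}\qquad \En(u)\doteq\frac12\la u,Lu\ra+\sum_{x\in\Lambda}V_x(u_x),\qquad u\in\R^\Lambda,
\end{equation}
where
\[
(Lu)_x=(2d+m^2)u_x-\sum_{y\in\Lambda,\ |y-x|=1}u_y .
\]
Distances in $\Z^d$ are taken in the $\ell^1$ norm. The potentials satisfy two hypotheses.
\begin{itemize}
\item[{\bf (A1)}] {\it The $V_x$ are independent copies of a centered stationary Gaussian process $V$ on $\R$, with covariance $\int e^{ikt}\mu(dk)$. The measure $\mu$ has finite moments of all orders.}
\item[{\bf (A2)}] {\it Either {\rm(i)} $\mu$ is supported on $\Z$ and $\mu(\{1\}),\mu(\{2\})>0$, or {\rm(ii)} on a neighborhood of the origin $\mu$ dominates a positive multiple of Lebesgue measure.}
\end{itemize}
Case (i) describes periodic media, such as charge density waves. Case (ii) describes interfaces and directed polymers, and holds whenever the covariance is integrable with positive integral. Neither case restricts the amplitude of $V$.

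\begin{definition}
A {\bf ground state} is a global minimizer $u^*$ of \eqref{en}. If $\lambda_j$ are the eigenvalues of $D^2\En(u^*)$, the {\bf frequencies} are $\omega_j=\sqrt{\lambda_j}$. The {\bf density of states} $\nu_\Lambda$ is the expectation of the measure $|\Lambda|^{-1}\sum_j\delta_{\lambda_j}$.
\end{definition}

Our goal is to show that $\nu_\Lambda$ converges as the cube $\Lambda$ grows, and that the limiting density $g$ of the frequencies satisfies
\begin{equation}\label{law}
g(\omega)=\bigl(g_0+o(1)\bigr)\,\omega^4\quad\hbox{as }\omega\to0,\qquad 0<g_0<\infty .
\end{equation}
For comparison, the massless lattice without disorder has $g(\omega)\asymp\omega^{d-1}$.

The exponent $4$ appears in the soft potential model of glasses \cite{IKP}. For pinned chains it was predicted by Aleiner and Ruzin \cite{AR}; see also \cite{Fo}. Gurarie and Chalker \cite{GC} argued that it is universal for excitations of disordered ground states which are not Goldstone modes. Numerical evidence in glasses is reviewed in \cite{LB}. The underlying heuristic treats a soft mode as one degree of freedom, whose Taylor coefficients have a smooth joint density. In a large system this needs justification: the ground state correlates all entries of the Hessian, and a mode may spread over many sites. Rigorous work on \eqref{en} has addressed the fluctuations of ground states \cite{DEHP} and the limit where $u_x$ has infinitely many components \cite{BBM}. In that limit the Hessian was computed by the replica method in \cite{FL}. We are not aware of an earlier proof of \eqref{law}, or of the value of the exponent, for an interacting lattice system.

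Our starting point is an idea of Bressan, Mazzola and Nguyen \cite{BMN}. At a conjugate point of an optimal control problem, they show that optimality forces a third derivative of the cost to vanish. By independent quadratic and cubic perturbations of the terminal cost, they deduce that conjugate points generically have codimension two. Here a lattice site $x$ takes the place of the terminal point, and the perturbations are Gaussian coordinates of $V_x$. The third order condition becomes an inequality, and the transversality theorem is replaced by the area formula.

Section~\ref{s2} contains the necessary conditions. In Section~\ref{s3} we show that the inverse Hessian decays exponentially, even when $m=0$. This allows us, in Section~\ref{s4}, to reduce the problem to a single site. The law \eqref{law} is proved in Section~\ref{s5}.

\section{Necessary conditions for ground states}\label{s2}

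We write $P,E$ for the law of the potentials and its expectation. Positive constants $C,c$ depend only on $d$, $\mu$ and an upper bound for $m$. Given $V=(V_x)_{x\in\Lambda}$, define
\[
\A(h)\doteq\frac12\la h,Lh\ra+\sum_x\bigl[V_x(h_x)-V_x(0)-V_x'(0)h_x\bigr],
\]
\[
D_x\doteq V_x''(0),\qquad H\doteq L+{\rm diag}(D_x),\qquad S\doteq\{V;\ \A(h)\ge0\hbox{ for all }h\in\R^\Lambda\}.
\]
The set $S$ is convex, and $H$ is positive semidefinite on $S$. For $A\subset\Lambda$, the corresponding objects are denoted by $L_A,H_A,S_A$. Thus $L_A,H_A$ are principal submatrices, and $S\subset S_A$. Empty determinants equal $1$.

The next lemma is a Kac--Rice formula. It uses the statistical tilt symmetry of \eqref{en}, which is also basic in \cite{DEHP}.

\begin{lemma}\label{KR}
The ground state is almost surely unique. The law $\bP$ of the translated potentials $V(u^*+\cdot)=(V_x(u^*_x+\cdot))_x$ is
\begin{equation}\label{kr}
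d\bP=\frac{\det H}{\det L}\,\one_S\,dP .
\end{equation}
In particular, $E[\det H_A\,\one_{S_A}]=\det L_A$ for every finite set $A$.
\end{lemma}

\pf Almost surely each $V_x$ grows at most linearly, so $\En(u)-\la f,u\ra$ has a minimizer $u(f)$ for every $f\in\R^\Lambda$. The minimum value is concave in $f$. It is thus differentiable at a.e.\ $f$, and there the minimizer is unique.

Up to an additive constant, the substitution $u\mapsto u+L^{-1}f$ turns this problem into \eqref{en} with translated potentials, which again have law $P$. By Fubini's theorem, uniqueness therefore holds almost surely for each $f$, and the law of $V(u(f)+\cdot)$ does not depend on $f$.

A point $u$ is a minimizer exactly when $f=Lu+V'(u)$ and $V(u+\cdot)\in S$. For a probability density $\eta$ and a measurable $\Phi\ge0$, the area formula gives
\[
\int\eta(f)\,\Phi\bigl(V(u(f)+\cdot)\bigr)df=\int\eta\bigl(Lu+V'(u)\bigr)\,(\Phi\one_S\det H)\bigl(V(u+\cdot)\bigr)du .
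\]
Take expectations and use stationarity on the right. Since $\int\eta(Lu+V'(0))\,du=1/\det L$, we obtain \eqref{kr}. \qed

From now on we study $H$ under $\bP$, with expectation $\bE$. It has the law of $D^2\En(u^*)$ and is almost surely positive definite.

We next choose the perturbations. In case (i) of {\bf (A2)} let $q(t)=1-\cos t$ and $\mathcal Z=2\pi\Z$. In case (ii) let $q(t)=\frac{3}{2\ve^2}\bigl(1-\frac{\sin^2\ve t}{\ve^2t^2}\bigr)$, with $\ve$ small, and $\mathcal Z=\{0\}$. In both cases every element of $\mathcal Z$ is a period of $q$ and of $V$, and
\begin{equation}\label{q}
q(t)=\tfrac12t^2+O(t^4),\qquad q(t)\asymp\min\{1,{\rm dist}(t,\mathcal Z)^2\},\qquad (q')^2\le2q .
\end{equation}
The last inequality follows from $q\ge0$ and $q''\le1$.

Up to additive constants, $q$, $qq'$ and $q^2$ belong to the Cameron--Martin space of $V$. Indeed, in case (i) they are trigonometric polynomials of degree at most two. In case (ii), after subtracting constants, they are $L^2$ functions with spectrum in $[-4\ve,4\ve]$. Ignoring these constants, which do not affect $\A$, we can write
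\begin{equation}\label{dec}
V_x=V_x^\perp+\theta_{x,1}\,q+\theta_{x,2}\,qq'+\theta_{x,3}\,q^2 .
\end{equation}
Under $P$, the vector $\theta_x\in\R^3$ is independent of $V_x^\perp$ and has a centered Gaussian density $\gamma$. Let $\F_x$ be generated by $V_x^\perp$ and by all $V_y$, $y\ne x$. Set
\[
K_x\doteq1+|\theta_x|+\max_{0\le j\le5}\ \sup_t\frac{|V_x^{(j)}(t)|}{1+|t|}.
\]
By Fernique's theorem, $K_x$ has exponential moments of all orders under $P$.

When $H$ is positive definite, call $G=H^{-1}$. For a given site $x$, define
\[
s_x\doteq\frac1{G_{xx}}=\frac{\det H}{\det H_{\Lambda\setminus x}},\quad \psi_y\doteq s_xG_{xy},\quad b_x\doteq\frac13\sum_yV_y'''(0)\psi_y^3,\quad M_x\doteq\sum_yK_y\psi_y^4 .
\]
The vector $\psi$ plays the role of a Jacobi field. It is determined by $\psi_x=1$ and $H\psi=0$ on $\Lambda\setminus x$, and so does not depend on $V_x$. Hence $s_x-\theta_{x,1}$ and $b_x-\theta_{x,2}$ are $\F_x$-measurable.

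The following is a quantitative form of the third order condition in \cite{BMN}. For one degree of freedom it is the inequality used in \cite{AR,GC,IKP}.

\begin{lemma}\label{third}
If $V\in S$ and $H$ is positive definite, then $b_x^2\le Cs_xM_x$.
\end{lemma}

\pf For all $t\in\R$, $V_y(t)$ differs from its cubic Taylor polynomial by at most $CK_yt^4$. Since $\la\psi,H\psi\ra=s_x$, we have
\[
0\le\A(t\psi)\le t^2\bigl(\tfrac12s_x+\tfrac12b_xt+CM_xt^2\bigr).
\]
The quadratic factor must have a nonpositive discriminant. \qed

We also need a global lower bound on $\A$. A related nondegeneracy estimate, for random Hamilton--Jacobi equations, is due to Khanin and Zhang \cite{KZ}.

\begin{lemma}\label{gap}
Let $\ell$ be a deterministic linear form with $\ell(h)^2\le\la h,Lh\ra$ for all $h$. For every $T>0$, with $\bP$-probability at least $1-4/T$ one has $\ell(h)^2\le T\A(h)$ for all $h$.
\end{lemma}

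\pf Write $\ell=\la v,\cdot\ra$, so that $\la v,L^{-1}v\ra\le1$. Under $P$, consider the convex function
\[
e(f)=\max_u\{f\ell(u)-\En(u)\},\qquad f\in\R .
\]
By the substitution in Lemma~\ref{KR}, $e'(f)-\la v,L^{-1}v\ra f$ is a stationary integrable process. Thus $e'$ has nonnegative stationary increments, with mean slope at most $1$.

Apply the maximal ergodic inequality to these increments on finer and finer dyadic grids, in both directions. With probability at least $1-4/T$, we obtain $|e'(f)-e'(0)|\le T|f|/2$ for a.e.\ $f$. Since $e'(0)=\ell(u^*)$, integration gives
\[
f\ell(h)-\bigl[\En(u^*+h)-\En(u^*)\bigr]\le Tf^2/4\qquad\hbox{for all }f,h .
\]
The bracket is $\A(h)$ for the translated potentials. Choose $f=2\ell(h)/T$. \qed

\section{Decay of the inverse Hessian}\label{s3}

Our estimates will hold on average over the sites. Let $\oP,\oE$ refer to the joint law of $V\sim\bP$ and of an independent site $x$, uniform in $\Lambda$. Quantities attached to sites outside $\Lambda$ are set to zero. Thus $\oE X_{x+v}\le\oE X_x$ for every nonnegative field $(X_y)$ and every $v\in\Z^d$.

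The increasingly ordered eigenvalues of $L$ satisfy
\begin{equation}\label{eig}
\lambda_j(L)\ge(j/|\Lambda|)^2 .
\end{equation}
Indeed, $L$ dominates the Dirichlet second difference operator in the first coordinate. This is a direct sum over segments, and on a segment of $n$ sites its eigenvalues are $4\sin^2\frac{\pi i}{2n+2}\ge(i/n)^2$. Hence $L$ has at most $|\Lambda|\sqrt t$ eigenvalues in $[0,t]$.

For nonempty $A\subset\Lambda$, the Hadamard--Fischer inequality and eigenvalue interlacing now give
\begin{equation}\label{HF}
\det H\,\one_S\le\det H_{\Lambda\setminus A}\one_{S_{\Lambda\setminus A}}\prod_{y\in A}CK_y,\qquad
\frac{\det L_{\Lambda\setminus A}}{\det L}\le\Bigl(\frac{e|\Lambda|}{|A|}\Bigr)^{2|A|}.
\end{equation}

\begin{lemma}\label{mom}
For all $k\geq 0$ one has $\oP(K_x\ge k)\le Ce^{-k/3}$.
\end{lemma}

\pf If $|A|=n$, then Lemma~\ref{KR} and \eqref{HF} yield
\[
\bP(K_y\ge k\hbox{ for all }y\in A)\le(e|\Lambda|/n)^{2n}(Ce^{-k})^n .
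\]
Sum over all such $A$. The probability that at least $n$ sites have $K_y\ge k$ is at most $\min\{1,(n_0/n)^{3n}\}$, where $n_0=Ce^{-k/3}|\Lambda|$. The sum of these bounds over $n\ge1$ is at most $\int_0^\infty\min\{1,(n_0/t)^3\}dt=3n_0/2$. \qed

Let $\Sigma\subset\R^3$ be the set of values of $\theta_x$ for which $V\in S$, the other variables being fixed. Let $s(\theta)$ be the corresponding value of $s_x$. By \eqref{kr}, the conditional density of $\theta_x$ given $\F_x$ is
\begin{equation}\label{cond}
J^{-1}\gamma(\theta)\,s(\theta)\,\one_\Sigma(\theta),\qquad J\doteq\int_\Sigma\gamma(\theta)s(\theta)\,d\theta .
\end{equation}
Integrating over $\theta_2,\theta_3$ defines the conditional density $p_x(s)$ of $s_x$ at every $s\in\R$. It vanishes for $s\le0$.

\begin{lemma}\label{weg}
With $\bP$-probability one, for all $s>0$,
\begin{equation}\label{pb}
p_x(s)\le CK_x^7\min\{1,s\},\qquad p_x(s)\le CK_x^5M_x^{1/2}s^{3/2}.
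\end{equation}
Here $K_x$ and $M_x$ are evaluated at the actual sample.
\end{lemma}

\pf {\bf 1.} Since $|qq'|$ and $q^2$ are bounded by $Cq$, the set $\Sigma$ is mapped into itself by every translation $\xi$ in the cone $\xi_1\ge C(|\xi_2|+|\xi_3|)$. Such a translation increases $s$ by $\xi_1$. Given $\theta\in\Sigma$, integrate over the part of this cone where $|\xi|\le(1+|\theta|)^{-1}$. This shows that
\begin{equation}\label{J}
J\ge c\,\gamma(\theta)(1+|\theta|)^{-4}\qquad\hbox{for all }\theta\in\Sigma .
\end{equation}
Use \eqref{J} at $\theta$ when $|\theta|\le CK_x$, and at the actual value $\theta_x\in\Sigma$ otherwise. Since $\gamma$ is Gaussian, we obtain
\[
J^{-1}\gamma(\theta)\le CK_x^4e^{-|\theta|/K_x}\qquad\hbox{for all }\theta\in\Sigma .
\]

{\bf 2.} The Schur complement $s(\theta)$ is at most the corresponding diagonal entry of $H$, hence at most $CK_x+|\theta_1|$. Integrating over $\theta_2,\theta_3$ gives the first bound.

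For the second, consider the region $(n-1)K_x\le|\theta|<nK_x$, $n\ge1$. There $\theta_3$ lies in an interval of length $2nK_x$. Apply Lemma~\ref{third} to the potential with parameter $\theta$. Since $M_x\ge K_x$, it confines $\theta_2$ to an interval of length $C\sqrt{nsM_x}$. Summing over $n$ completes the proof. \qed

Expanding a cofactor of $H$ gives the familiar formula
\begin{equation}\label{saw}
G_{xy}\det H=\sum_{\pi:x\to y}\det H_{\Lambda\setminus\pi},
\end{equation}
where $\pi$ runs over the self-avoiding nearest neighbor paths in $\Lambda$, endpoints included. In particular $G_{xy}\ge0$. The same holds for the matrix $G^x\doteq H_{\Lambda\setminus x}^{-1}$, extended by zero. Since $G_{yz}=G^x_{yz}+\psi_y\psi_z/s_x$, we have
\begin{equation}\label{Gx}
0\le G^x_{yz}\le G_{yz}.
\end{equation}

We shall use the following standard transport and concentration inequalities \cite{BL,Le}.
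\begin{itemize}
\item[{\bf (T)}] {\it Let $\nu'$ be a probability on $\R^n$ whose density is $e^{-|D|^2/2\kappa}$ times a log-concave function. Any probability $\nu\le B\nu'$ can be coupled with $\nu'$ so that the mean of $|D-D'|^2$ is at most $2\kappa\log B$. Under $\nu'$, a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2\kappa}$.}
\end{itemize}
The law of $D=(D_x)$ under $\bP$ has this form, with $\kappa=E\,V''(0)^2$. Indeed, the determinant is log-concave on positive definite matrices. Moreover $D\mapsto P(S\,|\,D)$ is log-concave, because $S$ is convex and Gaussian measures are log-concave \cite{Bo}.

\begin{theorem}\label{decay}
For each $1\le\beta<2$ there exist $C_\beta,c_\beta>0$, independent of $\Lambda$, such that
\[
\oE\,G_{x,x+v}^{\,\beta}\le C_\beta\,e^{-c_\beta|v|}\qquad\hbox{for all }v\in\Z^d .
\]
\end{theorem}

\pf {\bf 1.} Lemmas~\ref{mom} and~\ref{weg} give $\oP(s_x\le\ve)\le C\ve^2$. Since $2G_{xy}\le G_{xx}+G_{yy}$, it follows that
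\begin{equation}\label{apr}
\oE\,G_{x,x+v}^{\,\beta}\le C_\beta\qquad\hbox{for all }0<\beta<2 .
\end{equation}

{\bf 2.} Let $0<\tau\le1$. Primes will refer to the model with $m^2+\tau$ in place of $m^2$. Set
\[
\alpha\doteq P\bigl(V''(0)\ge-2d-m^2-1\bigr)<1 .
\]
For any path $\pi$, the event $S'$ implies $S'_{\Lambda\setminus\pi}$ and also $H'_{zz}\ge0$ for each $z\in\pi$. Under $P$ these events are independent. Using \eqref{saw} for $H'$, then Lemma~\ref{KR}, and then \eqref{saw} for $L'$, we find
\begin{equation}\label{first}
\bE'G'_{xy}\le\sum_{\pi:x\to y}\alpha^{|\pi|}\frac{\det L'_{\Lambda\setminus\pi}}{\det L'}\le\alpha^{|x-y|}(L')^{-1}_{xy}\le\frac{\alpha^{|x-y|}}\tau .
\end{equation}

{\bf 3.} We have $S\subset S'$, and $\det H\le\det H'$ on $S$. Hence $\bP\le B\bP'$ with $B=\det L'/\det L$. By \eqref{eig},
\[
\log B\le\sum_{j\ge1}\log\bigl(1+\tau|\Lambda|^2/j^2\bigr)\le C\sqrt\tau\,|\Lambda| .
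\]
By {\bf (T)}, we can couple $H$ and $H'$ so that $\oE|H_{xx}-H'_{xx}|\le C\tau^{1/4}$. The resolvent identity gives
\[
G_{xy}\le G'_{xy}+\sum_zG_{xz}\,|H_{zz}-H'_{zz}|\,G'_{zy}.
\]
Take fourth roots, with $y=x+v$ and $z=y+w$. H\"older's inequality, \eqref{apr} for both models, and \eqref{first} yield
\[
\oE\,G_{x,x+v}^{1/4}\le\bigl(\alpha^{|v|}/\tau\bigr)^{1/4}+C\tau^{1/16}\sum_{w\in\Z^d}\min\bigl\{1,\alpha^{|w|}/\tau\bigr\}^{1/4}.
\]
The last sum is at most $C(1+|\log\tau|)^d$. With $\tau=\alpha^{|v|/2}$, the right hand side is at most $Ce^{-c|v|}$. Interpolation with \eqref{apr} completes the proof. \qed

Write $[y]\doteq(1+|y-x|)^{d+1}$, so that $\sum_y[y]^{-1}\le C$. Bounding a supremum by a sum, we conclude that for a small $c_0>0$
\begin{equation}\label{Gam}
\Gamma\doteq\sup_{y,z}\frac{G_{yz}\,e^{c_0|y-z|}}{[y]}\qquad\hbox{satisfies}\qquad\oE\,\Gamma^{1.9}\le C .
\end{equation}
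Since $0\le\psi_y\le CK_xG_{xy}$, we also have
\begin{equation}\label{psi}
\oE\,\psi_{x+v}\le Ce^{-c|v|}.
\end{equation}

\section{Soft modes at a single site}\label{s4}

In this section we find the exact behavior of $p_x(s)$ as $s\to0$. From now on $\Lambda$ is a cube. With $\varpi\doteq L\one\ge0$, one has
\[
\la h,Lh\ra=\sum_{\{y,z\}\subset\Lambda,\ |y-z|=1}(h_y-h_z)^2+\sum_y\varpi_yh_y^2 .
\]
Let $\Omega_k$ be the event where $\Gamma\le k$ and, for all $y\in\Lambda$, all neighbors $z\in\Lambda$ of $y$, and all $h$,
\[
K_y\le k[y],\qquad(h_y-h_z)^2\le k[y]\A(h),\qquad\varpi_yh_y^2\le k[y]\A(h).
\]
Lemmas~\ref{gap} and~\ref{mom}, together with \eqref{Gam}, give $\oP(\Omega_k)\ge1-C/k$. Constants $C_k,c_k$ may depend also on $k$, but not on $\Lambda$, $x$ or the sample. Summing along a shortest path from $x$ to $y$, on $\Omega_k$ we obtain
\begin{equation}\label{coer}
(h_y-h_x)^2+\varpi_yh_x^2\le C_k[y]^2\A(h).
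\end{equation}
Consider the value function
\[
F(t)\doteq\min\{\A(h);\ h_x=t\}.
\]

\begin{lemma}\label{exp}
On $\Omega_k$ there is a number $a_x$, with $|s_x|+|b_x|+|a_x|\le C_k$, such that $R\doteq F-s_xq-b_xqq'-a_xq^2$ satisfies
\begin{equation}\label{R}
R(t)\le C_k|t|^5\quad\hbox{for }|t|\le c_k,\qquad R(t)\ge-C_kq(t)^{5/2}\quad\hbox{for all }t\in\R .
\end{equation}
\end{lemma}

\pf {\bf 1.} Define
\[
\chi_y\doteq-\frac12\sum_zG^x_{yz}V_z'''(0)\psi_z^2,\qquad h\doteq t\psi+t^2\chi .
\]
Then $h_x=t$. By \eqref{Gx} and the definition of $\Omega_k$, we have $|\psi_y|+|\chi_y|\le C_ke^{-c|y-x|}$. Let $|t|\le c_k$, so that all $|h_y|\le1$. By the choice of $\psi$ and $\chi$, the terms of order $t$ and $t^2$ in $\partial_y\A(h)$ cancel for $y\ne x$. Hence
\begin{equation}\label{grad}
|\partial_y\A(h)|\le C_k|t|^3e^{-c|y-x|},\qquad y\ne x .
\end{equation}
Moreover $\la\chi,H\psi\ra=0$. Taylor's formula thus gives $\A(h)=\frac12s_xt^2+\frac12b_xt^3+a't^4+O_k(|t|^5)$, with all coefficients bounded by $C_k$. For a suitable $a_x$ this reads
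\begin{equation}\label{Ah}
\A(h)=(s_xq+b_xqq'+a_xq^2)(t)+O_k(|t|^5).
\end{equation}
Since $F(t)\le\A(h)$, the first inequality in \eqref{R} follows.

{\bf 2.} For $|\xi|\le1$ and every $r\in\R$,
\begin{multline*}
\bigl|V_y(\xi+r)-V_y(\xi)-V_y(r)+V_y(0)-(V_y'(\xi)-V_y'(0))r\bigr|\\
=\Bigl|\int_0^\xi\bigl(V_y'(\eta+r)-V_y'(\eta)-V_y''(\eta)r\bigr)d\eta\Bigr|\le CK_y|\xi|r^2 .
\end{multline*}
Now let $\zeta\in\mathcal Z$, let $r\in\R^\Lambda$ satisfy $r_x=\zeta$, and put $\tilde r=r-\zeta\one$. Since $\zeta$ is a period of each $V_y$, we obtain
\[
\A(h+r)\ge\A(h)+\A(r)+\la\nabla\A(h),\tilde r\ra+\zeta\la h,\varpi\ra-C\sum_yK_y|h_y|\tilde r_y^2 .
\]
Observe that $\tilde r_x=0$ and $|\zeta|\le\zeta^2$. Using \eqref{grad}, and \eqref{coer} applied to $r$, for $|t|\le c_k$ we find
\[
\A(h+r)\ge\A(h)+(1-C_k|t|)\A(r)-C_k|t|^3\A(r)^{1/2}\ge\A(h)-C_kt^6 .
\]
Therefore $F(\zeta+t)\ge\A(h)-C_kt^6$. By \eqref{Ah} and \eqref{q}, the second inequality in \eqref{R} holds within distance $c_k$ of $\mathcal Z$. At all other points it holds because $F\ge0$ and $q$ is bounded away from zero. \qed

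\begin{theorem}\label{site}
On $\Omega_k$ the limit $p_x^0\doteq\lim_{s\to0+}s^{-3/2}p_x(s)$ exists and satisfies $c_k\le p_x^0\le C_k$. For each $k$, the convergence is uniform in $\Lambda$, $x$ and the sample.
\end{theorem}

\pf {\bf 1.} Let $\theta^0=\theta_x-(s_x,b_x,a_x)$, so that $|\theta^0|\le C_k$. By \eqref{dec}, the point $\theta^0+(s,b,a)$ lies in $\Sigma$ exactly when
\begin{equation}\label{pos}
R+sq+bqq'+aq^2\ge0\qquad\hbox{on }\R .
\end{equation}
Let $I(s,a)$ be the set of all $b$ for which this holds. Then
\begin{equation}\label{pint}
p_x(s)=\frac sJ\int_\R\int_{I(s,a)}\gamma\bigl(\theta^0+(s,b,a)\bigr)\,db\,da .
\end{equation}
By \eqref{cond} and \eqref{J}, $c_k\le J\le C_k$. For $0<s\le1$ and $b\in I(s,a)$, Lemma~\ref{third} gives $b^2\le C_ks(1+|a|+|b|)$. Hence
\begin{equation}\label{Ib}
|b|\le C_k\sqrt{s(1+|a|)} .
\end{equation}
Define $a_0\doteq\sup_{q>0}(-R/q^2)$. By \eqref{R}, $0\le a_0\le C_k$. Given $\eta>0$, we claim that
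\begin{equation}\label{Ilim}
s^{-1/2}|I(s,a)|\to2\sqrt{2a_+}\ \one_{\{a>a_0\}}\qquad\hbox{as }s\to0,
\end{equation}
for $|a|\le1/\eta$ and $|a-a_0|\ge\eta$, at a rate depending only on $k,\eta$.

{\bf 2.} Assume $a\le a_0-\eta$. By \eqref{R}, we have $-R/q^2\le C_kq^{1/2}$, while $R/q^2=O_k(|t|)$ near $t=0$. The supremum $a_0$ is thus approached within $\eta/2$ at some point where $q\ge c(k,\eta)>0$. At this point $R+aq^2\le-\eta q^2/2$. In view of \eqref{Ib}, $I(s,a)$ is empty for small $s$.

{\bf 3.} Assume $a\ge a_0+\eta$. Evaluate \eqref{pos} at $t=\pm\sqrt{2s/a}$ and divide by $q(t)$. By \eqref{R} and \eqref{Ib}, every $b\in I(s,a)$ satisfies $2s-|b|\sqrt{2s/a}\ge-o(s)$. Thus $|b|\le\sqrt{2as}+o(\sqrt s)$.

Conversely, fix $0<\ve<\eta$ and let $b^2\le2(a-\ve)s$. Where $C_kq^{1/2}\le\ve$, the left hand side of \eqref{pos} is at least
\[
q\bigl(s-|b|\sqrt{2q}+(a-\ve)q\bigr)\ge0 .
\]
Elsewhere it is at least $q(\eta q-|b|\sqrt{2q})$, which is nonnegative for $s$ small enough, depending on $k,\eta,\ve$. Hence $b\in I(s,a)$, and \eqref{Ilim} is proved.

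{\bf 4.} By \eqref{Ib}, the values of $a$ excluded in \eqref{Ilim} contribute to $s^{-3/2}p_x(s)$ an amount which tends to zero with $\eta$, uniformly for $s\le1$. From \eqref{pint} we obtain uniform convergence to
\[
p_x^0=\frac2J\int_{a_0}^\infty\sqrt{2a}\ \gamma\bigl(\theta^0+(0,0,a)\bigr)\,da\in[c_k,C_k].
\]
\qed

\section{The density of states at low frequency}\label{s5}

We now pass from the Schur complements $s_x$ to the eigenvalues of $H$. We use spectral averaging and fractional moments, in the spirit of \cite{AM,We}.

\begin{theorem}\label{main}
Let $d\ge1$, $m\ge0$, and assume {\bf (A1)}--{\bf (A2)}. For every cube $\Lambda$, the measure $\nu_\Lambda$ has a density $\rho_\Lambda\le C$. Moreover, there are constants $c\le\kappa_\Lambda\le C$ such that
\begin{equation}\label{unif}
\lim_{\lambda\to0+}\ \sup_\Lambda\ \bigl|\lambda^{-3/2}\rho_\Lambda(\lambda)-\kappa_\Lambda\bigr|=0 .
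\end{equation}
\end{theorem}

\pf {\bf 1.} We distribute the mass of each eigenvector among the sites where it is locally largest. Let $w(v)=(1+|v|)^{-40(d+1)}$, so that $w(v+v')\ge w(v)w(v')$. For $\varphi\ne0$ define
\[
B_y(\varphi)\doteq\sum_zw(y-z)\varphi_z^8,\qquad\Pi_x(\varphi)\doteq\varphi_x^8\sum_y\frac{w(x-y)\varphi_y^2}{B_y(\varphi)} .
\]
Then $\Pi_x$ is homogeneous of degree two, and $\sum_x\Pi_x(\varphi)=\|\varphi\|_2^2$.

Assume $\varphi_x=1$ and set $\|\varphi\|_*\doteq\sup_y[y]^{-5}|\varphi_y|\ge1$. We have $\varphi_y^2\le B_y^{1/4}$ and $B_y\ge w(x-y)B_x\ge w(x-y)\|\varphi\|_*^8$. Therefore
\begin{equation}\label{Pi}
\frac{w(x-y)\varphi_y^2}{B_y(\varphi)}\le[y]^{-10}\|\varphi\|_*^{-6},\qquad\Pi_x(\varphi)\le C\|\varphi\|_*^{-6}.
\end{equation}

{\bf 2.} For $\lambda$ outside the spectrum of $H_{\Lambda\setminus x}$, let $\varphi^\lambda$ be the solution of
\[
\varphi_x=1,\qquad(H-\lambda)\varphi=0\quad\hbox{on }\Lambda\setminus x .
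\]
It is $\F_x$-measurable, and $\varphi^0=\psi$. Taking the inner product with $\psi$ gives
\[
(H-\lambda)\varphi^\lambda=\bigl(s_x-\sigma(\lambda)\bigr)\delta_x,\qquad\sigma(\lambda)\doteq\lambda\la\psi,\varphi^\lambda\ra .
\]
Differentiating in $\lambda$ and taking the inner product with $\varphi^\lambda$, we find $\sigma'(\lambda)=\|\varphi^\lambda\|_2^2$.

Condition on $\F_x$. A given number can be an eigenvalue of $H$, with an eigenvector not vanishing at $x$, for at most one value of $s_x$. Hence, for a.e.\ $s_x$, the eigenvectors not vanishing at $x$ are precisely the multiples of the $\varphi^\lambda$ with $\sigma(\lambda)=s_x$. Let $\varphi_j$ be an orthonormal basis of eigenvectors. For Borel $f\ge0$, the change of variable $s=\sigma(\lambda)$ gives
\[
\bE\Bigl[\sum_jf(\lambda_j)\Pi_x(\varphi_j)\Bigm|\F_x\Bigr]=\int f(\lambda)\,p_x(\sigma(\lambda))\,\Pi_x(\varphi^\lambda)\,d\lambda .
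\]
Summing over $x$, we see that $\nu_\Lambda$ has the density
\begin{equation}\label{rho}
\rho_\Lambda(\lambda)=\oE\bigl[p_x(\sigma(\lambda))\,\Pi_x(\varphi^\lambda)\bigr].
\end{equation}
This is defined for every $\lambda$: since $D$ has a density, almost surely $\lambda$ is not an eigenvalue of any $H_A$. By \eqref{pb}, \eqref{Pi} and Lemma~\ref{mom}, $\rho_\Lambda\le C$. For $\lambda>0$, set
\[
X_\lambda\doteq\lambda^{-3/2}p_x(\sigma(\lambda))\Pi_x(\varphi^\lambda),\qquad X_0\doteq p_x^0\,\|\psi\|_2^3\,\Pi_x(\psi),\qquad\kappa_\Lambda\doteq\oE X_0 .
\]

{\bf 3.} We claim that $X_\lambda\to X_0$ in $\oP$-probability, uniformly in $\Lambda$. Let $Q^A=(H_A-\lambda)^{-1}$. Each diagonal entry $Q^A_{zz}$ has the form $1/(s_z-Y)$, with $Y$ measurable with respect to $\F_z$. Hence \eqref{pb} gives $\bE|Q^A_{zz}|^{1/2}\le C\,\bE K_z^7$. For $y\ne z$ one has
\[
(Q^A_{yz})^2=Q^A_{yy}\bigl(Q^A_{zz}-Q^{A\setminus y}_{zz}\bigr).
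\]
Therefore $\oE|Q^{\Lambda\setminus x}_{x+v,x+v'}|^{1/2}\le C$ for all $v,v'\ne0$.

On $\Lambda\setminus x$ we have $\varphi^\lambda-\psi=\lambda Q^{\Lambda\setminus x}\psi$. By \eqref{psi} and the Cauchy--Schwarz inequality, $\oE|(\varphi^\lambda-\psi)_{x+v}|^{1/4}\le C\lambda^{1/4}$. Thus, outside an event of probability at most $Ck^{-1/4}$,
\begin{equation}\label{close}
|\varphi^\lambda_y-\psi_y|\le k\lambda[y]^4\qquad\hbox{for all }y .
\end{equation}
Assume that \eqref{close} and $\Omega_k$ both hold. Since $\psi$ decays exponentially,
\[
\sigma(\lambda)/\lambda=\|\psi\|_2^2+O_k(\lambda),\qquad1\le\|\psi\|_2\le C_k .
\]
For each fixed value of $y-x$, we have $B_y(\varphi^\lambda)-B_y(\psi)\to0$ uniformly, while $B_y\ge w(x-y)$. The termwise bound in \eqref{Pi} then gives $\Pi_x(\varphi^\lambda)-\Pi_x(\psi)\to0$ uniformly. By Theorem~\ref{site}, $X_\lambda\to X_0$ uniformly on this event. Since $k$ is arbitrary, the claim follows.

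{\bf 4.} It remains to prove uniform integrability. By \eqref{Pi}, the first bound in \eqref{pb}, H\"older's inequality and \eqref{Gam},
\begin{equation}\label{bad}
\oE\bigl[X_\lambda\one_{\{\lambda\Gamma>1\}}\bigr]\le C\lambda^{-3/2}\,\oP(\lambda\Gamma>1)^{0.9}\le C\lambda^{0.21}.
\end{equation}
On the event $\lambda\Gamma\le1$ we use the identity $\psi=\varphi^\lambda-\lambda G^x\varphi^\lambda$. By \eqref{Gx} and \eqref{Gam}, it implies
\[
0\le\hat\psi_y\doteq\one_{\{\lambda\Gamma\le1\}}\frac{\psi_y}{\|\varphi^\lambda\|_*}\le\min\bigl\{\psi_y,\ C[y]^6\bigr\}.
\]
Together with \eqref{psi}, this shows that every moment of $\hat\psi_{x+v}$ decays exponentially in $|v|$, uniformly in $\lambda$ and $\Lambda$. The second bound in \eqref{pb}, which comes from the third order condition, now yields
\[
X_\lambda\one_{\{\lambda\Gamma\le1\}}\le CK_x^5\Bigl(\sum_yK_y\hat\psi_y^4\Bigr)^{1/2}\Bigl(\sum_y[y]^5\hat\psi_y\Bigr)^{3/2}\|\varphi^\lambda\|_*^{\,2+3-6}.
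\]
The last factor is at most $1$. By Lemma~\ref{mom} and the inequalities of H\"older and Minkowski, the right hand side is bounded in $L^2(\oP)$, uniformly in $\lambda$ and $\Lambda$. The same estimate, with $\lambda=0$, applies to $X_0$.

Combined with step {\bf 3} and \eqref{bad}, this gives $\sup_\Lambda\oE|X_\lambda-X_0|\to0$ and $\kappa_\Lambda\le C$. In view of \eqref{rho}, we have proved \eqref{unif}.

{\bf 5.} Fix $k$ so that $\oP(\Omega_k)\ge1/2$ for all cubes. On $\Omega_k$ we have $p_x^0\ge c_k$, $\|\psi\|_2\ge1$ and $\Pi_x(\psi)\ge1/B_x(\psi)\ge c_k$. Hence $\kappa_\Lambda\ge c$. \qed

\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{main}, let $\Lambda=\{1,\dots,n\}^d$ and $n\to\infty$. Almost surely, the empirical distribution of the frequencies at the ground state converges weakly to a deterministic probability measure. This measure has a density $g$ which satisfies \eqref{law}.
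\end{corollary}

\pf {\bf 1.} Fix $r<n$. Let $\Lambda'\subset\Lambda$ be a regular array of cubes of side $r$, separated by corridors of width one, such that
\[
\ve\doteq|\Lambda\setminus\Lambda'|/|\Lambda|\le C(1/r+r/n).
\]
The model on $\Lambda'$ consists of independent copies of the model on one cube $\Lambda_r$ of side $r$. Call $\bP'$ its law \eqref{kr}. By \eqref{HF}, the marginal of $\bP$ on $\Lambda'$ is at most $(C/\ve)^{2\ve|\Lambda|}\bP'$. Hence {\bf (T)} provides a coupling in which $\sum_{\Lambda'}|D_x-D'_x|^2$ has mean at most $C|\Lambda|\ve\log(C/\ve)$.

Let $f\in C^1_c(\R)$. By interlacing, $|{\rm tr}f(H)-{\rm tr}f(H_{\Lambda'})|\le C_f\ve|\Lambda|$. By the Hoffman--Wielandt inequality, both traces are Lipschitz functions of $D$, with constant $C_f|\Lambda|^{1/2}$. Therefore
\[
\Bigl|\int f\,d\nu_\Lambda-\int f\,d\nu_{\Lambda_r}\Bigr|\le C_f\sqrt{\ve\log(C/\ve)} .
\]
Letting $n\to\infty$ and then $r\to\infty$, we see that $\int f\,d\nu_\Lambda$ converges. The first moments $\oE H_{xx}$ are bounded, so $\nu_\Lambda$ converges weakly to a probability measure $\nu$.

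By the concentration bound in {\bf (T)}, $|\Lambda|^{-1}{\rm tr}f(H)$ deviates from its mean by more than $t$ with probability at most $2e^{-c_ft^2|\Lambda|}$. Almost sure convergence follows from the Borel--Cantelli lemma, applied to a countable dense family of functions $f$.

{\bf 2.} Since $\rho_\Lambda\le C$, the limit $\nu$ has a density $\rho$. Along a subsequence, $\kappa_\Lambda\to\kappa_\infty\in[c,C]$. The uniform upper and lower bounds in \eqref{unif} pass to the weak limit. After a change on a null set, $\rho(\lambda)=(\kappa_\infty+o(1))\lambda^{3/2}$. Since $g(\omega)=2\omega\rho(\omega^2)$, we obtain \eqref{law} with $g_0=2\kappa_\infty$. \qed

\begin{remark}{\rm
Hypothesis {\bf (A2)} provides the three independent perturbations in \eqref{dec}. In the periodic case the second harmonic may be arbitrarily weak, but a potential with a single harmonic is not covered. The proof also uses that $u_x$ is scalar, through the positivity in \eqref{saw}, and that the minimum is global. We make no claim about vector displacements or metastable states.}
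\end{remark}

\end{document}
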